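\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corr}[theorem]{Corollary}

\def\A{\mathbf{A}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Fbar{\overline{\F}}
\def\Qbar{\overline{\Q}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\PSp{\mathrm{PSp}}
\def\PGSp{\mathrm{PGSp}}
\def\Gal{\mathrm{Gal}}
\def\Ind{\operatorname{Ind}}
\def\rec{\operatorname{rec}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
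\def\CT{\operatorname{CT}}
\def\Lef{\operatorname{Lef}}
\def\Nm{\mathrm{Nm}}
\def\rhobar{\overline{\rho}}
\def\chibar{\overline{\chi}}
\def\ebar{\overline{\epsilon}}
\def\wG{\widetilde{G}}
\def\wGamma{\widetilde{\Gamma}}

\begin{document}

\title{Simple Galois Groups over $\Q$ Ramified at Two Prescribed Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Gross~\cite{Gross} predicted that, for every prime~$p$, some non-solvable Galois extension of~$\Q$ is unramified outside~$p$. (We always allow ramification at infinity.) For $p\ge 11$ such extensions come from modular forms of level one~\cite{SerreCong}, and the remaining primes were treated in~\cite{Dembele,DGV,Dieulefait}. These constructions give finitely many groups for each~$p$. The next question is to decide for which finite sets of primes~$S$ \emph{infinitely many} non-abelian simple groups are Galois groups of extensions of~$\Q$ unramified outside~$S$. (See~\cite{Harbater,Hoelscher,Pollak} for the general problem of which groups occur for a given~$S$.)

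The Hurwitz spaces used by Roberts and Venkatesh~\cite{RobV} require~$S$ to contain the prime divisors of the order of a non-abelian simple group, and hence at least three primes. Automorphic methods need less ramification. Wiese~\cite{Wiese} realized $\PSL_2(\F_{\ell^k})$, for infinitely many~$k$, by fields ramified only at~$\ell$ and one other prime. Khare, Larsen and Savin~\cite{KLS} went on to realize $\PSp_{2n}(\F_{\ell^k})$ or $\PGSp_{2n}(\F_{\ell^k})$ for infinitely many~$k$. In both papers, however, the auxiliary ramification is supplied by the Chebotarev density theorem and changes as~$k$ grows. Chenevier and Clozel~\cite{CC} do work with two arbitrary primes~$p$ and~$\ell$, and show that the extensions unramified outside~$p\ell$ generate~$\Qbar_p$, but they do not determine the global Galois groups. We answer the question for every set~$S$ with at least two elements.

\begin{theorem}\label{theorem:main}
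Let~$p$ and~$\ell$ be distinct primes, and let $n\ge1$. For infinitely many~$k$, there is a Galois extension of~$\Q$, unramified outside~$p\ell$, whose Galois group is
$$\PSp_{2n}(\F_{\ell^k})\quad\text{or}\quad \PGSp_{2n}(\F_{\ell^k}).$$
The same statement holds with $\PSp_{2n}(\F_{\ell^k})$ alone:
\begin{itemize}
\item for every~$n$, if $\ell=2$;
\item for infinitely many~$n$, if~$p$ is odd and $\ell\ge5$.
\end{itemize}
In particular, given any two primes, infinitely many non-abelian finite simple groups, of unbounded rank, are Galois groups of extensions of~$\Q$ unramified outside those two primes.
\end{theorem}

For the last assertion, take $\ell=2$ if~$2$ is one of the two primes, and otherwise let~$\ell$ be the larger one.

Our fields are cut out by the mod~$\ell$ representations~$\rhobar$ attached to self-dual cusp forms on~$\GL_{2n}$. As with the good dihedral primes of Khare and Wintenberger~\cite{KW}, and as in~\cite{Wiese,KLS}, a supercuspidal component at~$p$ makes~$\rhobar$ irreducible. The difficulty is to prevent~$\rhobar$ from being induced. In~\cite{KLS} this is achieved by making the auxiliary prime split in every field from which~$\rhobar$ might be induced, and that option is gone once~$p$ is prescribed. We use the \emph{unramified} primes instead. We prove that, as the conductor at~$p$ grows, the mod~$\ell$ Satake parameters at any finite set of other primes become Zariski dense (Theorem~\ref{theorem:dense}). The theorem of Larsen and Pink~\cite{LP} then determines the image.

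The density statement is a mod~$\ell$ counterpart of the equidistribution of Hecke eigenvalues for Plancherel measure~\cite{SerreEqui}. The twisted trace formula, in the form used in~\cite{BLS,CC}, computes any given moment of the Hecke eigenvalues exactly once the level at~$p$ is deep enough. The answer is a Plancherel moment times a factor of constant $\ell$-adic valuation. If all the eigenvalues of some Hecke operator vanished modulo~$\ell$, its moment of order~$\ell^j$ would be divisible by nearly~$\ell^j$. We show that every Hecke operator which is non-zero modulo~$\ell$ has a multiple whose Plancherel moments of order~$\ell^j$ all have the same valuation.

Two limitations of the argument should be mentioned.

\begin{remark}{\bf Two primes versus one.}
We do not know whether a single prime suffices. It is essential for us that the index of the level grows by powers of a prime different from~$\ell$. Indeed, only finitely many odd irreducible two-dimensional mod~$\ell$ representations are unramified outside~$\ell$ (\cite{Khare}), so one expects to have to let~$n$ grow.
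\end{remark}

\begin{remark}{\bf The exponent~$k$.}
We can make~$k$ large, but we cannot prescribe it. The two groups in Theorem~\ref{theorem:main} are distinguished by a quadratic character, and our proof that this character is trivial needs~$k$ to be divisible by a suitable power of~$2$. We can arrange this only for certain~$n$; Proposition~\ref{prop:simple} gives the precise condition.
\end{remark}

\section{The representation at $p$}

In this section, we write down the local condition which will make our residual representations irreducible. Fix $p\neq\ell$ and~$n$, and identify~$\C$ with~$\Qbar_\ell$. A bar over a representation denotes its semisimplified reduction to~$\Fbar_\ell$. We write~$\rec$ for the local Langlands correspondence and~$\epsilon$ for the $\ell$-adic cyclotomic character. Put
$$J=\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix},\qquad \theta(g)=J\,{}^tg^{-1}J^{-1},\qquad G=\PGL_{2n}.$$
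The group of fixed points of~$\theta$ in~$\GL_{2n}$ is~$\Sp_{2n}$.

Let $E/\Q_p$ be the unramified extension of degree~$2n$, with Frobenius~$\phi$. Write $x^*=\phi^n(x)$, and let~$E^+$ be the fixed field of~$*$. If $\OO_E=\OO_{E^+}[w]$, then
$$(x,y)\mapsto\tr_{E^+/\Q_p}\frac{xy^*-x^*y}{w-w^*}$$
is a perfect alternating form on~$\OO_E$. A symplectic basis gives an embedding $\OO_E\subset M_{2n}(\Z_p)$ such that $J\,{}^txJ^{-1}=x^*$.

Choose $\beta\in\OO_E$ with $\beta^*=-\beta$ and $E=\Q_p(\beta)$. This is possible because the $(-1)$-eigenspace of~$*$ lies in no proper subfield. When~$p$ is odd, we make a more careful choice. By the primitive normal basis theorem~\cite{LS}, some generator of~$\F_{p^n}^\times$ has non-zero trace, and we let~$\beta$ be a square root of its Teichm\"uller lift. Thus
\begin{equation}\label{eq:beta}
\OO_E=\Z_p[\beta]\quad\text{and}\quad \tr(\beta^2)\in\Z_p^\times\qquad(p\text{ odd}).
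\end{equation}

We also fix an integer~$r$, which is either~$1$ or, if~$p$ is odd, an odd prime $r\ne\ell$ dividing $p^n+1$ such that~$p$ is not a primitive root modulo~$r$. (The case $r>1$ is needed only in~\S\ref{section:simple}.) Let $u\in\OO_E^\times$ have order~$r$. Then $uu^*=1$, so $\theta(u)=u$.

\begin{df}
For $a\ge1$, let $K_a=1+p^aM_{2n}(\Z_p)$ and $K_a'=\langle u\rangle K_a$. Define characters~$\psi_a$ of~$K_a$ and~$\tau_a$ of~$K'_a$ by
$$\psi_a(1+p^aX)=\exp\bigl(2\pi i\tr(\beta X)/p^a\bigr),\qquad \tau_a(u^jg)=\exp(2\pi ij/r)\,\psi_a(g).$$
\end{df}

Since~$u$ commutes with~$\beta$, the function~$\tau_a$ is indeed a character. The relation $\beta^*=-\beta$ shows that it is $\theta$-invariant and that $\tr\beta=0$. The scalars in~$K_a'$ lie in~$K_a$, because~$r$ is prime to~$p-1$, and so~$\tau_a$ is trivial on them. We use the same names for the images of~$K_a$ and~$K_a'$ in~$G(\Q_p)$.

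\begin{prop}\label{prop:local}
Let~$a$ be sufficiently large, and let~$\pi$ be an irreducible smooth representation of~$G(\Q_p)$ containing~$\tau_a$.
\begin{enumerate}
\item No representation induced from a proper parabolic subgroup contains~$\psi_a$. In particular,~$\pi$ is supercuspidal.
\item The reduction of~$\rec(\pi)$ is irreducible.
\item If~$p$ is odd, then $\rec(\pi)\simeq\Ind_{W_E}^{W_{\Q_p}}\chi$ for a character~$\chi$ of~$E^\times$ which agrees with~$\tau_a$ on $\langle u\rangle(1+p^a\OO_E)$. If in addition~$\pi$ is self-dual, then $\chi\circ\phi^n=\chi^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Krasner's lemma, if~$a$ is large then every element of $\beta+p^aM_{2n}(\Z_p)$ has irreducible characteristic polynomial. Let~$P$ be any proper parabolic subgroup of~$\GL_{2n}(\Q_p)$, with unipotent radical~$U$. The orthogonal complement of~$\mathrm{Lie}\,U$ for the trace form is~$\mathrm{Lie}\,P$. If~$\psi_a$ were trivial on $K_a\cap U$, we would therefore have $\beta\in\mathrm{Lie}\,P+p^aM_{2n}(\Z_p)$, which is impossible. Mackey's formula now gives~(1).

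The same argument applies with coefficients in~$\Fbar_\ell$. The representation~$\pi$ is integral, its reduction~$\overline\pi$ is irreducible, and~$\overline\pi$ contains~$\overline\psi_a$. Since~$K_a$ is a pro-$p$ group,~$\overline\pi$ is not a subquotient of any properly induced representation; that is,~$\overline\pi$ is supercuspidal. Vign\'eras~\cite{Vigneras} proved that this is equivalent to the irreducibility of the reduction of~$\rec(\pi)$, which gives~(2).

Suppose that~$p$ is odd. The group $E^\times K_a$ normalizes~$\psi_a$ and is abelian modulo~$\ker\psi_a$, so~$\pi$ contains a character~$\Lambda$ of $E^\times K_a$ extending~$\tau_a$. By~\eqref{eq:beta}, the compact induction of~$\Lambda$ is the irreducible representation which Howe's construction~\cite{Howe} attaches to~$\Lambda|_{E^\times}$. It is therefore equal to~$\pi$. As~$E$ is unramified, Henniart's theorem~\cite{Henniart} says that its parameter is induced from an unramified twist~$\chi$ of~$\Lambda|_{E^\times}$. If~$\pi$ is self-dual, then $\chi^{-1}=\chi\circ\phi^j$ for some~$j$, and restricting to $1+p^a\OO_E$ shows that $j\equiv n \pmod{2n}$.
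\end{proof}

From now on,~$a$ is always large enough for Proposition~\ref{prop:local} to hold.

\section{Moments of Hecke eigenvalues}

\begin{df}
Let~$\cA_a$ be the finite set of self-dual cuspidal automorphic representations~$\Pi$ of~$G(\A_\Q)$ such that:
\begin{itemize}
\item $\Pi_\infty$ has cohomology with trivial coefficients;
\item $\Pi_\ell$ is the Steinberg representation;
\item $\Pi_p$ contains~$\tau_a$;
\item $\Pi_q$ is unramified for every prime $q\nmid p\ell$.
\end{itemize}
\end{df}

For $q\nmid p\ell$, the Satake parameter of~$\Pi_q$ has determinant one and is conjugate to its inverse. It is therefore represented by an element~$s_q(\Pi)$ of the diagonal torus~$T$ of~$\Sp_{2n}$. For $g\in\Sp_{2n}$, put
$$e(g)=(\tr g,\ \tr\wedge^2g,\ \ldots,\ \tr\wedge^ng).$$
The Weyl-invariant Laurent polynomials on~$T$, over any ring, are exactly the polynomials in the coordinates of~$e$. Let~$\mu_q$ be the probability measure on the maximal compact subgroup of~$T(\C)$ whose density is proportional to
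$$\prod_\alpha\frac{1-x^\alpha}{1-q^{-1}x^\alpha},$$
where~$\alpha$ runs over all the roots of~$\Sp_{2n}$. This is the unramified Plancherel measure of~$\SO_{2n+1}(\Q_q)$.

Let~$\Sigma$ be a finite set of primes not dividing~$p\ell$. By an \emph{invariant polynomial} we mean a Laurent polynomial~$z$ on~$T^\Sigma$ which is invariant under the product~$W$ of the Weyl groups. We write~$z(\Pi)$ for its value at $(s_q(\Pi))_{q\in\Sigma}$, and we put $\mu=\prod_{q\in\Sigma}\mu_q$. Finally, let
$$\cK=\Q_\ell^{\mathrm{ur}}(\sqrt q:q\in\Sigma),$$
a discretely valued field which does not depend on~$a$. The aim of this section is the following.

\begin{prop}\label{prop:moments}
There are a constant $C\ne0$, integers~$b(a)$, and integers~$c_a(\Pi)$ for $\Pi\in\cA_a$, such that the sums
$$S_a(z)=\sum_{\Pi\in\cA_a}c_a(\Pi)\,z(\Pi)$$
have the following properties.
\begin{enumerate}
\item If the invariant polynomial~$z$ has coefficients in~$\cK$, then $S_a(z)\in\cK$.
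\item For each invariant polynomial~$z$, and all~$a$ sufficiently large in terms of~$z$,
$$S_a(z)=C\,p^{b(a)}\int z\,d\mu.$$
\end{enumerate}
\end{prop}

\subsection{The twisted trace formula}
Let $\wG=G\theta$ be the non-identity component of $G\rtimes\langle\theta\rangle$. The map $g\theta\mapsto gJ$ identifies~$\wG$ with the space of non-degenerate bilinear forms up to scalars, and turns conjugation by~$x$ into $B\mapsto xB\,{}^tx$. For $\gamma=g\theta$, the matrix
$$\delta(\gamma)=g\,\theta(g)\in\SL_{2n}$$
does not depend on the lift of~$g$ to~$\GL_{2n}$, and maps to~$\gamma^2$ in~$G$. Over any field of characteristic zero, $\delta(\gamma)=1$ if and only if~$gJ$ is alternating, that is, if and only if~$\gamma$ is conjugate to~$\theta$. The centralizer of~$\theta$ is~$\PGSp_{2n}$. We fix Haar measures, rational at the finite places, and write~$O_\gamma$ for orbital integrals.

The cuspidal cohomology $H^*_{\mathrm{cusp}}$ of the tower of locally symmetric spaces of~$G$, with constant coefficients, is defined over~$\Q$ (\cite[Th\'eor\`eme~3.19]{Clozel}). A function $f\in C_c^\infty(\wG(\A_f))$ acts on it with finite rank, and we put
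$$\Lef(f)=\sum_i(-1)^i\tr\bigl(f\mid H^i_{\mathrm{cusp}}\bigr).$$
This number lies in the field generated by the values of~$f$.

We use the following simple form of Arthur's twisted trace formula. The Lefschetz functions and the formula itself are in~\cite[\S\S8--10]{BLS}. The case of~$\GL_{2n}$, including the archimedean orbital integrals, is worked out in~\cite[\S\S2--3]{CC}; see~\cite{LW} for the general trace formula.

\begin{theorem}\label{theorem:trace}
There are functions $f_\infty\in C_c^\infty(\wG(\R))$ and $f_\ell\in C_c^\infty(\wG(\Q_\ell))$, the latter with rational values, with the following properties.
\begin{enumerate}
\item Let~$\pi$ be an irreducible unitary representation of~$G(\Q_\ell)$, extended to $G(\Q_\ell)\rtimes\langle\theta\rangle$. The trace of~$f_\ell$ on~$\pi$ is~$\pm1$ if~$\pi$ is trivial or Steinberg, and is zero otherwise.
\item The orbital integrals $O_\theta(f_\infty)$ and $O_\theta(f_\ell)$ are non-zero.
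\item Let $f=\bigotimes_{v<\infty} f_v$ have component~$f_\ell$ at~$\ell$. Suppose that the function $g\mapsto f_p(g\theta)$ acts by zero on every representation induced from a proper parabolic subgroup. Then
$$\Lef(f)=\sum_\gamma c(\gamma)\,O_\gamma(f_\infty\otimes f).$$
Here~$\gamma$ runs over the elliptic semisimple conjugacy classes in~$\wG(\Q)$, and the volume factors $c(\gamma)\neq0$ do not depend on~$f$.
\end{enumerate}
\end{theorem}

\subsection{The unramified orbital integrals}
Let~$h$ belong to the spherical Hecke algebra of~$G(\Q_q)$. Write~$h\theta$ for the function $g\theta\mapsto h(g)$, and~$\widehat h$ for the restriction to~$T$ of the Satake transform of~$h$. Let~$h_0$ be the unit of the algebra.

\begin{lemma}\label{lemma:spherical}
We have $O_\theta(h\theta)=O_\theta(h_0\theta)\int\widehat h\,d\mu_q$.
\end{lemma}

\begin{proof}
Put $t=q^{-1}$ and $(t)_m=\prod_{i=1}^m(1-t^i)$. We may assume that~$h$ is the characteristic function of the double coset with elementary divisors $\lambda_1\ge\dots\ge\lambda_{2n}\ge0$. By~\cite[V.3]{Macdonald},
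$$\widehat h=q^{\sum_i(n+\frac12-i)\lambda_i}\,P_\lambda(x_1^{\pm1},\ldots,x_n^{\pm1};t),$$
where~$P_\lambda$ is the Hall--Littlewood polynomial. Call~$\lambda$ \emph{paired} if it has the form $(\nu_1,\nu_1,\ldots,\nu_n,\nu_n)$, and in that case let~$m_j$ be the number of~$i$ with $\nu_i=j$. The symplectic vanishing identity of Rains and Vazirani~\cite{RainsV}, whose Hall--Littlewood form is proved in~\cite{Venkateswaran}, states that
$$\int P_\lambda(x_1^{\pm1},\ldots,x_n^{\pm1};t)\,d\mu_q=
\begin{cases}(t^2)_n\big/\prod_{j\ge0}(t^2)_{m_j}&\text{if $\lambda$ is paired,}\\0&\text{otherwise.}\end{cases}$$

On the other hand, up to a constant, $O_\theta(h\theta)$ is the volume of the set of alternating matrices~$B$ with elementary divisors~$\lambda$, for the invariant measure $|\mathrm{Pf}(B)|^{1-2n}dB$. This set is empty unless~$\lambda$ is paired. If~$\lambda$ is paired, it is a single $\GL_{2n}(\Z_q)$-orbit, whose volume for~$dB$ is
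$$q^{-\sum_i(4i-3)\nu_i}\,(t)_{2n}\Big/\prod_{j\ge0}(t^2)_{m_j}$$
(see~\cite[\S2]{HS}). On this orbit $|\mathrm{Pf}(B)|=q^{-\sum\nu_i}$. Since
$$\sum_{i=1}^n\bigl((2n-1)-(4i-3)\bigr)\nu_i=\sum_{i=1}^{2n}(n+\tfrac12-i)\lambda_i,$$
dividing by the value at $\lambda=0$ gives the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moments}}
We apply Theorem~\ref{theorem:trace} to the function~$f$ with the following components.
\begin{itemize}
\item At~$p$, we put $f_p(g\theta)=\vol(K_a')^{-1}\tau_a(g)^{-1}$ for $g\in K_a'$, and $f_p=0$ elsewhere. This is permitted by Proposition~\ref{prop:local}(1).
\item At $q\in\Sigma$, we take~$h_q\theta$ with~$h_q$ spherical.
\item At the remaining primes other than~$\ell$, we take~$h_0\theta$.
\end{itemize}
The $i$th standard Hecke operator at~$q$ has Satake transform $q^{i(2n-i)/2}\tr\wedge^i$. Thus every invariant polynomial over~$\cK$ is a $\cK$-linear combination of products $z=\prod_q\widehat h_q$ in which each~$h_q$ has integer values. By linearity, it suffices to treat such~$z$.

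Only self-dual cuspidal representations~$\Pi$ contribute to~$\Lef(f)$. By multiplicity one,~$\theta$ acts on such a~$\Pi$ as a tensor product of involutions, which we normalize to fix the spherical vectors away from~$p\ell$. The contribution of~$\Pi$ is then the product of~$z(\Pi)$ with three integers: the alternating trace of the involution on the cohomology of~$\Pi_\infty$, the trace of~$f_\ell$ on~$\Pi_\ell$, and the trace of the involution on the $\tau_a$-isotypic part of~$\Pi_p$. Call the product of these integers~$c_a(\Pi)$. Since~$\Pi_\ell$ is generic, only members of~$\cA_a$ contribute, and so
$$\Lef(f)=S_a(z).$$
The values of~$f$ lie in~$\Q(\zeta_{rp^a})\subset\Q_\ell^{\mathrm{ur}}$, which proves~(1).

To prove~(2) we isolate the class of~$\theta$ by shrinking the level, as in~\cite{RS,BLS}. Suppose that~$\gamma$ contributes to the geometric side. The characteristic polynomial of~$\delta(\gamma)$ has rational coefficients. They are integral outside $\Sigma\cup\{\ell\}$, and at the places in $\Sigma\cup\{\ell,\infty\}$ they are bounded independently of~$a$. Hence this polynomial belongs to a finite set which does not depend on~$a$. The condition at~$p$ makes it congruent modulo~$p^a$ to the characteristic polynomial of some~$u^{2j}$, so for large~$a$ the two polynomials are equal. If $u^{2j}\ne1$, its eigenvalues form a single orbit of primitive $r$th roots of unity under $\zeta\mapsto\zeta^p$. Its characteristic polynomial is then irrational, because~$p$ is not a primitive root modulo~$r$. Therefore~$\delta(\gamma)$ is unipotent. It is also semisimple, so $\delta(\gamma)=1$ and~$\gamma$ is conjugate to~$\theta$.

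It remains to compute~$O_\theta(f_p)$. If $g\in K_a'$ and $\delta(g\theta)=1$, then $g\in K_a$ because~$r$ is odd, and~$gJ$ is an alternating matrix congruent to~$J$ modulo~$p^a$. The map $X\mapsto XJ+J\,{}^tX$ sends~$M_{2n}(\Z_p)$ onto the integral alternating matrices, even when $p=2$. By successive approximation, $gJ=xJ\,{}^tx$ for some $x\in K_a$. Then $g=x\,\theta(x)^{-1}$, and $\tau_a(g)=1$. So the class of~$\theta$ meets the support of~$f_p$ in a single $K_a$-orbit, on which~$f_p$ is constant, and
$$O_\theta(f_p)=r^{-1}\vol\bigl(K_a\cap\PGSp_{2n}(\Q_p)\bigr)^{-1}.$$
The groups on the right are nested pro-$p$ groups, so this is a non-zero constant times a power of~$p$. Together with Lemma~\ref{lemma:spherical} and Theorem~\ref{theorem:trace}(2), this proves~(2). \qed

\section{Satake parameters modulo $\ell$}

Let $\Pi\in\cA_a$. By~\cite[Theorem~2.1.1]{BLGGT}, which includes the sign theorem of~\cite{BC}, there is a representation
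$$\rho_\Pi:G_\Q\to\GSp_{2n}(\Qbar_\ell)$$
with multiplier~$\epsilon^{1-2n}$, which is de Rham with Hodge--Tate weights $0,\ldots,2n-1$. Its Frobenius-semisimple Weil--Deligne representation at every prime~$v$, including $v=\ell$, is $\rec(\Pi_v\otimes|\det|^{(1-2n)/2})$. In particular,~$\rho_\Pi$ is unramified outside~$p\ell$, and the eigenvalues of~$s_q(\Pi)$ are $\ell$-adic units.

By Proposition~\ref{prop:local}(2), the reduction~$\rhobar_\Pi$ is irreducible. A stable lattice is therefore self-dual up to scaling, and~$\rhobar_\Pi$ takes values in~$\GSp_{2n}(\Fbar_\ell)$. The main step of the paper is the following.

\begin{theorem}\label{theorem:dense}
Let~$\Sigma$ be a finite set of primes not dividing~$p\ell$, and let~$\overline y$ be a non-zero invariant polynomial on~$T^\Sigma$ with coefficients in~$\Fbar_\ell$. For every sufficiently large~$a$, there is a $\Pi\in\cA_a$ such that~$\overline y$ does not vanish at the reduction of $(s_q(\Pi))_{q\in\Sigma}$.
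\end{theorem}

Let~$\OO$ be the ring of integers of~$\cK$, with uniformizer~$\varpi$ and residue field~$\Fbar_\ell$. Normalize the valuation by $v(\ell)=1$. The proof plays two lemmas against each other.

\begin{lemma}\label{lemma:powersums}
There is a constant~$c_0$, depending only on~$\cK$, with the following property. If $\alpha_1,\ldots,\alpha_m\in\Qbar_\ell$ have positive valuation and form a multiset stable under $\Gal(\Qbar_\ell/\cK)$, then
$$v\bigl(\alpha_1^{\ell^j}+\dots+\alpha_m^{\ell^j}\bigr)\ge j-c_0\qquad\text{for all } j\geq 0.$$
\end{lemma}

\begin{proof}
The polynomial $P(X)=\prod_i(1-\alpha_iX)$ lies in $1+\varpi X\OO[X]$. Expanding~$\log P$ in powers of $P-1$, we see that all its coefficients have valuation at least $-c_0:=\min_{i\ge1}(i\,v(\varpi)-v(i))$. The coefficient of~$X^N$ in~$\log P$ is $-N^{-1}\sum_i\alpha_i^N$.
\end{proof}

\begin{lemma}\label{lemma:unit}
Let~$y$ be an invariant polynomial over~$\OO$ with non-zero reduction. There is an invariant polynomial~$y'$ over~$\OO$ such that, for $z=yy'$, the numbers $\int z^{\ell^j}d\mu$ with $j\ge0$ are non-zero and all have the same valuation.
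\end{lemma}

\begin{proof}
Choose a total order on the character lattice of~$T^\Sigma$ which is compatible with addition. Let~$\Phi$ be the set of roots of~$\Sp_{2n}^\Sigma$, and let~$\kappa$ be the sum of the positive ones. For a root~$\alpha$ of the factor indexed by~$q$, put $t_\alpha=q^{-1}\in\OO^\times$. Define
$$d=\prod_{\alpha\in\Phi}(1-t_\alpha x^\alpha),\qquad \Delta=\prod_{\alpha\in\Phi}(1-x^\alpha),\qquad\Delta_+=\prod_{\alpha>0}(1-x^\alpha).$$
The Weyl denominator formula gives
\begin{equation}\label{eq:weyl}
\sum_{w\in W}w(\Delta_+)=\Delta.
\end{equation}
Write~$\CT$ for the constant term of a Laurent polynomial. The density of~$\mu$ is proportional to~$\Delta/d$, and~\eqref{eq:weyl} gives $\CT(g\Delta)=|W|\CT(g\Delta_+)$ for invariant~$g$. Hence there is a constant $C_1\ne0$ such that
\begin{equation}\label{eq:CT}
\int (d\cdot g)\,d\mu=C_1\CT(g\Delta_+)
\end{equation}
for every invariant polynomial~$g$.

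Let~$\nu$ be the largest exponent which occurs in the reduction of~$y$, and put
$$m=\sum_{w\in W}x^{-w(\kappa+\nu)},\qquad y'=d\cdot m.$$
Let $N=\ell^j$. By~\eqref{eq:CT},
$$\int z^N d\mu=C_1\CT\bigl(d^{N-1}y^Nm^N\Delta_+\bigr).$$
We claim that the constant term on the right is a unit. Modulo~$\varpi$ we have $m^N\equiv\sum_wx^{-Nw(\kappa+\nu)}$. Apply~$w^{-1}$ to the term indexed by~$w$. Since~$d$ and~$y$ are invariant,~\eqref{eq:weyl} gives
$$\CT\bigl(d^{N-1}y^Nm^N\Delta_+\bigr)\equiv\CT\bigl(d^{N-1}\Delta\,y^Nx^{-N(\kappa+\nu)}\bigr)\pmod\varpi.$$
The reductions of~$d$ and~$\Delta$ both have largest exponent~$\kappa$. So the reduction of $d^{N-1}\Delta y^N$ has largest exponent $N(\kappa+\nu)$, and the right-hand side is its leading coefficient. This is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:dense}]
Lift~$\overline y$ to an invariant polynomial~$y$ over~$\OO$, and let~$z$ be as in Lemma~\ref{lemma:unit}. The valuation $v_0$ of $C\int z^{\ell^j}d\mu$ is finite and independent of~$j$. Fix an integer $j\geq 0$ with $j>v_0+c_0$. Since $p\ne\ell$, Proposition~\ref{prop:moments}(2) gives
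\begin{equation}\label{eq:val}
v\bigl(S_a(z^{\ell^j})\bigr)=v_0
\end{equation}
for all sufficiently large~$a$.

Fix such an~$a$, and suppose that $v(y(\Pi))>0$ for every $\Pi\in\cA_a$. Then also $v(z(\Pi))>0$. Consider the formal sum $\sum_\Pi c_a(\Pi)[z(\Pi)]$ of points of~$\Qbar_\ell$. All its power sums $S_a(z^i)$, for $i\geq 0$, lie in~$\cK$ by Proposition~\ref{prop:moments}(1). A finite formal sum is determined by its power sums, so this one is invariant under $\Gal(\Qbar_\ell/\cK)$. Its coefficients are integers, so it is a difference of two Galois-stable multisets. Applying Lemma~\ref{lemma:powersums} to each gives $v(S_a(z^{\ell^j}))\ge j-c_0>v_0$, which contradicts~\eqref{eq:val}.
\end{proof}

\section{Determining the residual image}

We now convert Theorem~\ref{theorem:dense} into a statement about Galois groups. In this section, algebraic groups are identified with their $\Fbar_\ell$-points. For $\Pi\in\cA_a$, let~$\Gamma$ be the image of~$\rhobar_\Pi$ in~$\PGSp_{2n}$, and let~$\wGamma$ be the preimage of~$\Gamma$ in~$\Sp_{2n}$. We record two facts.
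\begin{itemize}
\item For $q\nmid p\ell$, the reduction of~$e(s_q(\Pi))$ equals~$e(g)$ for a lift $g\in\wGamma$ of a geometric Frobenius element at~$q$.
\item The reduction of~$\rec(\Pi_p)$ is an unramified twist of~$\rhobar_\Pi|_{W_{\Q_p}}$ with trivial multiplier, so it takes values in~$\wGamma$.
\end{itemize}

We use the following result of Larsen and Pink~\cite[Theorem~0.5]{LP}. There is an algebraic representation~$V_0$ of~$\PGSp_{2n}$ such that, if a finite subgroup~$\Gamma$ has the same invariant subspaces in~$V_0$ as~$\PGSp_{2n}$, then
\begin{equation}\label{eq:LP}
(\PGSp_{2n}^F)^{\mathrm{der}}\subset\Gamma\subset\PGSp_{2n}^F
\end{equation}
for some Frobenius map~$F$, and the group on the left is simple.

Let~$\mathcal H$ be the family of stabilizers in~$\Sp_{2n}$ of those subspaces of~$V_0$ which are not $\Sp_{2n}$-invariant. Its members are proper closed subgroups containing~$-1$, cut out by equations of bounded degree. By B\'ezout's inequality, there are integers~$c_1$ and~$d_1$ such that every $H\in\mathcal H$ has at most~$c_1$ components, and the image under~$e$ of each coset of~$\pm H^\circ$ in~$H$ is either Zariski dense in affine $n$-space or contained in a hypersurface of degree at most~$d_1$.

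\begin{lemma}\label{lemma:group}
Let $H\subset\Sp_{2n}$ be a closed subgroup which contains~$-1$ and acts irreducibly on the standard representation. Suppose that every coset of~$\pm H^\circ$ in~$H$ has Zariski dense image under~$e$. Then either $H=\Sp_{2n}$, or $\ell=2$, $n\geq 2$, and~$H$ is conjugate to the connected group~$\SO_{2n}$.
\end{lemma}

\begin{proof}
If~$S$ is a maximal torus of~$H^\circ$, then $e(\pm H^\circ)=e(\pm S)$. Hence $\dim S=n$, and $-1\in H^\circ$. Let $c=[H:H^\circ]$. By density, each component of~$H$ contains an element~$g$ such that~$g^c$ has distinct eigenvalues. The element~$g^c$ lies in a maximal torus of~$H^\circ$, and this torus is its centralizer in~$\Sp_{2n}$. So $g\in H^\circ$, and~$H$ is connected.

Being irreducible,~$H$ is reductive. The weights of the standard representation all have the same length, so the Weyl group of~$H$ permutes them transitively. The only reflection subgroups of~$W(C_n)$ with this property are~$W(C_n)$ and, for $n\ge2$,~$W(D_n)$. In the first case~$H$ contains every root subgroup. In the second it contains exactly the short root subgroups. These generate~$\Sp_{2n}$ if $\ell\ne2$, and~$\SO_{2n}$ if $\ell=2$.
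\end{proof}

\begin{theorem}\label{theorem:image}
Let $B\ge1$. For every sufficiently large~$a$, there is a $\Pi\in\cA_a$ such that $|\Gamma|>B$ and, after conjugation,
$$\PSp_{2n}(\F_{\ell^k})\subset\Gamma\subset\PGSp_{2n}(\F_{\ell^k})$$
for some~$k$.
\end{theorem}

\begin{proof}
Let~$M$ be the compositum of all Galois extensions of~$\Q$ of degree at most~$c_1$ which are unramified outside~$p\ell$. By Hermite's theorem it is a number field. Let $P_1,\ldots,P_D$ be a basis for the polynomials of degree at most~$d_1$ in~$n$ variables. Choose distinct primes $q(\sigma,j)\nmid p\ell$, for $\sigma\in\Gal(M/\Q)$ and $1\le j\le D$, such that the geometric Frobenius at~$q(\sigma,j)$ is conjugate to~$\sigma$. Let~$\Sigma$ consist of these primes and one further prime~$q_0\nmid p\ell$.

The map~$e$ takes only finitely many values on elements whose image in~$\PGSp_{2n}$ has order at most~$B$. Let~$P_0$ be a non-zero polynomial vanishing at all these values. Apply Theorem~\ref{theorem:dense} to
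$$\overline y\bigl((s_q)_{q\in\Sigma}\bigr)=P_0(e(s_{q_0}))\prod_{\sigma}\det\Bigl(P_i\bigl(e(s_{q(\sigma,j)})\bigr)\Bigr)_{1\le i,j\le D},$$
which is non-zero because the~$P_i$ are linearly independent. For the resulting~$\Pi$, the first factor shows that $|\Gamma|>B$.

Suppose that $\wGamma\subset H$ for some $H\in\mathcal H$. The homomorphism $G_\Q\to H/{\pm}H^\circ$ factors through~$\Gal(M/\Q)$. Let~$H_\sigma$ be the coset to which~$\sigma$ maps. Then~$e(H_\sigma)$ contains the reductions of the~$D$ points $e(s_{q(\sigma,j)}(\Pi))$. Since the corresponding determinant is non-zero, these points lie on no hypersurface of degree at most~$d_1$. Hence~$e(H_\sigma)$ is dense for every~$\sigma$. Lemma~\ref{lemma:group}, applied to the proper subgroup~$\wGamma H^\circ$, now shows that $\ell=2$ and that~$\wGamma$ lies in a conjugate of~$\SO_{2n}$.

In that case~$p$ is odd, and Proposition~\ref{prop:local}(3) applies. Under $1+p^a\OO_E$, the representation~$\Ind\chibar$ is a sum of lines~$V_i$, for $i\in\Z/2n\Z$. They carry distinct non-trivial characters of odd order, the characters on~$V_i$ and~$V_{i+n}$ are inverse to each other, and a Frobenius element sends~$V_i$ to~$V_{i+1}$. The subspace $V_0\oplus\dots\oplus V_{n-1}$ is therefore totally singular for the invariant quadratic form, and it meets its Frobenius translate in dimension $n-1$. So Frobenius exchanges the two families of maximal totally singular subspaces, which no element of~$\SO_{2n}$ does.

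We conclude that~$\wGamma$ lies in no member of~$\mathcal H$, so~\eqref{eq:LP} holds. After conjugation,~$F$ is the standard $\ell^k$-power Frobenius, unless $(n,\ell)=(2,2)$ and~$\Gamma$ is a Suzuki group. It remains to exclude this last possibility, in which~$p$ is again odd. Abelian subgroups of odd order in a Suzuki group are cyclic. The group $1+p^{2a-1}\OO_E$ acts on~$\Ind\chibar$ through the additive characters of~$\OO_E/p$ given by the conjugates of~$\beta$. If its image is cyclic, then $\phi(\beta)\equiv s\beta\pmod p$ for some $s\in\F_p$, and $s^2=-1$ because $\phi^2(\beta)=-\beta$. It follows that $\tr(\beta^2)\equiv-\tr(\beta^2)\pmod p$, contrary to~\eqref{eq:beta}.
\end{proof}

The field cut out by $G_\Q\to\Gamma$ is unramified outside~$p\ell$, and $\PSp_{2n}(\F_{\ell^k})$ has index $\gcd(2,\ell-1)$ in $\PGSp_{2n}(\F_{\ell^k})$. Taking $r=1$ and letting~$B$ grow, we obtain the first assertion of Theorem~\ref{theorem:main}, together with the refinement for $\ell=2$.

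\section{Simple groups over $\Q$}\label{section:simple}

We complete the proof of Theorem~\ref{theorem:main} by making use of the prime~$r$. Assume that~$p$ and~$\ell$ are odd, and let~$2^m$ be the largest power of~$2$ dividing $p^2-1$.

\begin{prop}\label{prop:simple}
Suppose that $\ell-1$ does not divide~$2n$. Suppose also that $p^n+1$ has an odd prime divisor $r\ne\ell$ such that~$p$ is not a primitive root modulo~$r$ and the order of~$\ell$ modulo~$r$ is divisible by~$2^{m+1}$. If~$\tau_a$ is defined using this~$r$, then the group~$\Gamma$ of Theorem~\ref{theorem:image} is $\PSp_{2n}(\F_{\ell^k})$.
\end{prop}

\begin{proof}
Put $Q=\ell^k$, and let~$F$ raise matrix entries to the power~$Q$. For $g\in\wGamma$ we have $F(g)=\eta(g)g$, where $\eta:\Gamma\to\{\pm1\}$ is a character with kernel~$\PSp_{2n}(\F_Q)$. Regard~$\eta$ as a character of~$G_\Q$. It is enough to show that~$\eta$ is unramified at~$p$ and at~$\ell$, since it is then unramified at every finite prime.

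At~$p$, Proposition~\ref{prop:local}(3) gives $\Ind\chibar^Q\simeq(\Ind\chibar)\otimes\eta$, and hence
$$\chibar^Q=(\chibar\circ\phi^j)\cdot(\eta\circ\Nm_{E/\Q_p})$$
for some $j\in\Z/2n\Z$. Restricting to $1+p^a\OO_E$ gives $Q\beta\equiv\phi^{-j}(\beta)\pmod p$. Taking the trace of the square and using~\eqref{eq:beta}, we find that either $Q\equiv1\pmod p$ and $j=0$, or $Q\equiv-1\pmod p$ and $j=n$. In both cases $\chibar\circ\phi^j=\chibar^{\pm1}$, and evaluating at~$u$ gives $Q\equiv\pm1\pmod r$. The hypothesis on~$r$ then forces
$$2^m\mid k.$$
Consequently~$Q$ has odd order modulo~$p$, so we are in the first case, and $\eta\circ\Nm=\chibar^{Q-1}$.

The relation $\chi\circ\phi^n=\chi^{-1}$ shows that the order of~$\chi$ on~$\OO_E^\times$ divides $p^n+1$ times a power of~$p$. The $2$-part of this order divides~$2^m$, and~$2^m$ divides $Q-1$ because $2^m\mid k$. So $\eta\circ\Nm$ has odd order on~$\OO_E^\times$, and is therefore trivial there. The norm is surjective on units, so~$\eta$ is unramified at~$p$.

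At~$\ell$, the representation~$\rho_\Pi$ is semistable, and its monodromy operator~$N$ has a single Jordan block because~$\Pi_\ell$ is Steinberg. Its Frobenius slopes, like its Hodge--Tate weights, are $0,\ldots,2n-1$. The submodule~$\ker N^i$ has slopes $0,\ldots,i-1$, and so is weakly admissible with these same weights. Thus
$$(\rhobar_\Pi|_{I_\ell})^{\mathrm{ss}}\simeq\bigoplus_{i=0}^{2n-1}\ebar^{\,-i}.$$
Since~$k$ is even, every element of~$\F_\ell$ is a square in~$\F_Q$. Each~$\rhobar_\Pi(g)$ is therefore an $\F_Q^\times$-multiple of an element of~$\wGamma$, and $F\circ\rhobar_\Pi=\rhobar_\Pi\otimes\eta$. If~$\eta$ were ramified at~$\ell$, the multiset $\{0,\ldots,2n-1\}$ in $\Z/(\ell-1)\Z$ would be invariant under translation by $(\ell-1)/2$. But $\ell-1\nmid 2n$, so the residues of largest multiplicity form a proper non-empty cyclic interval, and no non-zero translation preserves such an interval. Hence~$\eta$ is unramified at~$\ell$.
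\end{proof}

\begin{lemma}\label{lemma:r}
If $\ell\ge5$, the hypotheses of Proposition~\ref{prop:simple} hold for infinitely many~$n$.
\end{lemma}

\begin{proof}
Let~$R$ be the product of~$2^{m+1}$ and the odd primes dividing $\ell-1$, and put $M=\Q(\zeta_R,p^{2/R})$. The element~$\sqrt p$ is not a $v$th power in~$\Q^{\mathrm{ab}}$ for any prime~$v$, because the real field $\Q(p^{1/2v})$ is not Galois. By Kummer theory,
$$M\cap\Q^{\mathrm{ab}}=\Q(\zeta_R,\sqrt p)\quad\text{and}\quad p^{1/R}\notin M\Q^{\mathrm{ab}}.$$
Consider an element of $\Gal(\Q^{\mathrm{ab}}/\Q)=\widehat\Z^\times$ whose component is $1+2^{m+1}$ at~$2$, is $1+v$ at each odd prime $v\mid R$, is a non-square at~$\ell$, and is~$1$ elsewhere. It fixes~$\zeta_R$ and~$\sqrt p$, so it lifts to an element of~$G_M$ which moves~$p^{1/R}$. The Chebotarev density theorem therefore gives an odd prime $r\ne p,\ell$ such that:
\begin{itemize}
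\item $r\equiv1\pmod R$, and $(r-1)/R$ is prime to~$R$;
\item $\ell$ is not a square modulo~$r$;
\item $p$ is an $(R/2)$th power modulo~$r$, but not an $R$th power.
\end{itemize}
The order of~$\ell$ modulo~$r$ is then divisible by~$2^{m+1}$. The order of~$p$ is~$2n_0$, where~$n_0$ divides $(r-1)/R$; in particular,~$p$ is not a primitive root. Let~$n$ be any multiple of~$n_0$ which is prime to~$R$. Then~$n$ is odd, so $r\mid p^n+1$. Moreover~$n$ is prime to~$\ell-1$, so $\ell-1\mid2n$ would force $\ell=3$.
\end{proof}

Theorem~\ref{theorem:image}, Proposition~\ref{prop:simple} and Lemma~\ref{lemma:r} give the remaining assertion of Theorem~\ref{theorem:main}.

\section{Complements}

The theorem carries over to arbitrary base fields. For a number field~$K$ and a set~$S$ of rational primes, let~$G_{K,S}$ be the Galois group of the maximal extension of~$K$ unramified outside the places above~$S$ and infinity.

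\begin{corr}
If~$S$ contains at least two primes, then~$G_{K,S}$ surjects onto a product $\prod_{i\ge1}\Gamma_i$ of pairwise non-isomorphic non-abelian finite simple groups, with the property that every finite group embeds in some~$\Gamma_i$.
\end{corr}

\begin{proof}
By Theorem~\ref{theorem:main}, there are extensions $L_i/\Q$, unramified outside~$S$, with simple Galois groups $\Gamma_i=\PSp_{2n_i}(\F_{\ell^{k_i}})$ and $3\le n_1<n_2<\cdots$. After discarding finitely many of them, we may assume that no~$\Gamma_i$ is a quotient of the Galois group of the normal closure of~$K$. The compositum of the~$L_i$ then has group $\prod_i\Gamma_i$ and is linearly disjoint from~$K$. Finally,~$\Gamma_i$ contains the symmetric group on~$n_i$ letters.
\end{proof}

\begin{remark}
The prime~$q_0$ in the proof of Theorem~\ref{theorem:image} may be replaced by any finite set of primes not dividing~$p\ell$. The fields of Theorem~\ref{theorem:main} can thus be chosen so that all the primes in such a set have residue degree larger than any given bound.
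\end{remark}

\begin{thebibliography}{BLGGT14}

\bibitem[BC11]{BC}
J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. \textbf{147} (2011), 1337--1352.

\bibitem[BLGGT14]{BLGGT}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. (2) \textbf{179} (2014), 501--609.

\bibitem[BLS96]{BLS}
A.~Borel, J.-P. Labesse, and J.~Schwermer, \emph{On the cuspidal cohomology of $S$-arithmetic subgroups of reductive groups over number fields}, Compositio Math. \textbf{102} (1996), 1--40.

\bibitem[CC09]{CC}
G.~Chenevier and L.~Clozel, \emph{Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. \textbf{22} (2009), 467--519.

\bibitem[Clo90]{Clozel}
L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990, pp.~77--159.

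\bibitem[Dem09]{Dembele}
L.~Demb\'el\'e, \emph{A non-solvable Galois extension of $\mathbf Q$ ramified at $2$ only}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 111--116.

\bibitem[DGV11]{DGV}
L.~Demb\'el\'e, M.~Greenberg, and J.~Voight, \emph{Nonsolvable number fields ramified only at $3$ and $5$}, Compos. Math. \textbf{147} (2011), 716--734.

\bibitem[Die12]{Dieulefait}
L.~Dieulefait, \emph{A non-solvable extension of $\mathbf Q$ unramified outside $7$}, Compos. Math. \textbf{148} (2012), 669--674.

\bibitem[Gro98]{Gross}
B.~H. Gross, \emph{Modular forms (mod $p$) and Galois representations}, Internat. Math. Res. Notices (1998), no.~16, 865--875.

\bibitem[Har94]{Harbater}
D.~Harbater, \emph{Galois groups with prescribed ramification}, Arithmetic geometry, Contemp. Math., vol. 174, Amer. Math. Soc., 1994, pp.~35--60.

\bibitem[Hen92]{Henniart}
G.~Henniart, \emph{Correspondance de Langlands--Kazhdan explicite dans le cas non ramifi\'e}, Math. Nachr. \textbf{158} (1992), 7--26.

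\bibitem[Hoe07]{Hoelscher}
J.~L. Hoelscher, \emph{Galois extensions ramified only at one prime}, arXiv:0712.1653.

\bibitem[How77]{Howe}
R.~Howe, \emph{Tamely ramified supercuspidal representations of $\mathrm{GL}_n$}, Pacific J. Math. \textbf{73} (1977), 437--460.

\bibitem[HS88]{HS}
Y.~Hironaka and F.~Sato, \emph{Spherical functions and local densities of alternating forms}, Amer. J. Math. \textbf{110} (1988), 473--512.

\bibitem[Kha06]{Khare}
C.~Khare, \emph{Serre's modularity conjecture: the level one case}, Duke Math. J. \textbf{134} (2006), 557--589.

\bibitem[KLS08]{KLS}
C.~Khare, M.~Larsen, and G.~Savin, \emph{Functoriality and the inverse Galois problem}, Compos. Math. \textbf{144} (2008), 541--564.

\bibitem[KW09]{KW}
C.~Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture. I}, Invent. Math. \textbf{178} (2009), 485--504.

\bibitem[LP11]{LP}
M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

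\bibitem[LS87]{LS}
H.~W. Lenstra, Jr. and R.~Schoof, \emph{Primitive normal bases for finite fields}, Math. Comp. \textbf{48} (1987), 217--231.

\bibitem[LW13]{LW}
J.-P. Labesse and J.-L. Waldspurger, \emph{La formule des traces tordue d'apr\`es le Friday Morning Seminar}, CRM Monograph Series, vol.~31, Amer. Math. Soc., 2013.

\bibitem[Mac95]{Macdonald}
I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second ed., Oxford University Press, 1995.

\bibitem[Pol19]{Pollak}
B.~Pollak, \emph{Ramification in the inverse Galois problem}, arXiv:1905.01363.

\bibitem[RaV07]{RainsV}
E.~Rains and M.~Vazirani, \emph{Vanishing integrals of Macdonald and Koornwinder polynomials}, Transform. Groups \textbf{12} (2007), 725--759.

\bibitem[RoV15]{RobV}
D.~P. Roberts and A.~Venkatesh, \emph{Hurwitz monodromy and full number fields}, Algebra Number Theory \textbf{9} (2015), 511--545.

\bibitem[RS89]{RS}
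J.~Rohlfs and B.~Speh, \emph{Automorphic representations and Lefschetz numbers}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 473--499.

\bibitem[Ser73]{SerreCong}
J.-P. Serre, \emph{Congruences et formes modulaires (d'apr\`es H. P. F. Swinnerton-Dyer)}, S\'eminaire Bourbaki, Exp.~416, Lecture Notes in Math., vol. 317, Springer, 1973, pp.~319--338.

\bibitem[Ser97]{SerreEqui}
J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997), 75--102.

\bibitem[Ven12]{Venkateswaran}
V.~Venkateswaran, \emph{Vanishing integrals for Hall--Littlewood polynomials}, Transform. Groups \textbf{17} (2012), 259--302.

\bibitem[Vig01]{Vigneras}
M.-F. Vign\'eras, \emph{Correspondance de Langlands semi-simple pour $\mathrm{GL}(n,F)$ modulo $\ell\ne p$}, Invent. Math. \textbf{144} (2001), 177--223.

\bibitem[Wie08]{Wiese}
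G.~Wiese, \emph{On projective linear groups over finite fields as Galois groups over the rational numbers}, Modular forms on Schiermonnikoog, Cambridge Univ. Press, 2008, pp.~343--350.

\end{thebibliography}

\end{document}
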